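# The space complexity of ℓ₂ heavy hitters in insertion streams

Claude

*Autonomous unpublished manuscript*

**Abstract.** Finding the ε-heavy hitters with respect to the ℓ₂ norm, in one pass over a polynomial-length insertion stream on [n], takes exactly
$$\Theta\big(\varepsilon^{-2}\log n+\varepsilon^{-2}\log(1/\varepsilon)\log\log n\big)$$
bits, for $n^{-1/2+\Omega(1)}\le\varepsilon\le 1/2$. Both bounds are new. In particular, $O(\varepsilon^{-2})$ machine words suffice if and only if $\log(1/\varepsilon)=O(\log n/\log\log n)$.

## 1. Introduction

A stream of at most $m$ items from $[n]$ defines a frequency vector $f$. In the *ℓ₂ heavy hitters problem*, a one-pass algorithm must, with probability at least 2/3, output a set containing every $i$ with $f_i\ge\varepsilon\|f\|_2$ and no $i$ with $f_i\le\frac\varepsilon2\|f\|_2$. Write $k=\varepsilon^{-2}$.

Bhattacharyya, Dey and Woodruff [BDW16] determined the bit complexity of the ℓ₁ version, completing a line of work that began with Misra and Gries [MG82]. The stronger ℓ₂ version remained open. For $m=\mathrm{poly}(n)$, the following was known.

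- CountSketch [CCF04] uses $O(k\log^2n)$ bits. This is optimal when deletions are allowed [JST11].
- For insertion streams, CountSieve [BCIW16] uses $O(k\log k\log n\log\log n)$ bits. BPTree [BCI+17] improved this to $O(k\log k\log n)$, the best previous upper bound.
- The best lower bound for constant error was the output size, $\Omega(k\log(n/k))$. Kamath, Price and Woodruff [KPW21] proved stronger bounds for very small error.
- For $k=O(2^{\sqrt{\log n}})$, the bound $O(k\log n)$ was known for randomly ordered streams [BGW20]. Velusamy and Yu [VY25] extended this to streams in which only the heavy hitters are randomly placed, given the norm in advance and a random oracle.

We close the gap. Neither previous bound is tight in general.

**Theorem 1.** Fix $\gamma>0$. For $4\le k\le n^{1-\gamma}$ and $n\le m\le\mathrm{poly}(n)$, the space complexity of ℓ₂ heavy hitters in insertion streams is
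$$\Theta(k\log n+k\log k\log\log n)\ \text{bits}.$$
The upper bound counts all stored random bits. The lower bound holds even with a free random oracle.

The algorithm also gives frequency estimates with a tail guarantee. Let $f_{-k}$ be $f$ with its $k$ largest entries set to zero. Let $w=\Theta(\log(nm))$ be the word size.

**Theorem 2.** For every integer $k\ge2$, there is a one-pass algorithm using $O(kw+k\log k\log w)$ bits that outputs an $O(k)$-sparse vector $\hat f$ such that, with probability at least 0.9,
$$0\le f_i-\hat f_i\le\|f_{-k}\|_2/\sqrt k\qquad\text{for all }i.$$

To get the upper bound in Theorem 1, apply Theorem 2 with parameter $\lceil16k\rceil$. Estimate $\|f\|_2$ within 10% by [AMS99], and report the items whose estimate is at least $0.6\varepsilon$ times the estimated norm. The hidden constants are large, and we do not optimize update time.

Section 2 proves the lower bound. Sections 3 and 4 prove Theorem 2. Notation introduced in a section is local to it, and $\lesssim$ hides absolute constants.

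## 2. The lower bound

On a stream of $\lfloor k\rfloor$ distinct items, the algorithm must output exactly those items. This gives $\Omega(k\log n)$, which is all we need when $k<n^{1/\log\log n}$. So assume $n^{1/\log\log n}\le k\le n^{1-\gamma}$, with $n$ large. We show that an $S$-bit algorithm has $S\gtrsim k\log k\log\log n$.

The idea is to plant decoys at many time scales. An algorithm can pay attention to only a limited number of item–time pairs. Hence at some scale it almost never examines the same item in two nearby time slots. If heavy items arrive in well-separated bursts at that scale, the algorithm must remember each burst it notices with a very low false-positive rate. That costs $\log\log n$ bits per burst.

We use information conditioned on earlier memory states, as in [BGW20]. Adding information over scales is in the spirit of Braverman and Zamir [BZ25]. Making a heavy item absent half of the time comes from [KPW21].

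### 2.1 Two lemmas

Information is measured in nats. Let $\psi(y)=y^2$ for $|y|\le1$ and $\psi(y)=2|y|-1$ otherwise. This function is convex and satisfies
$$\psi(uy)\le\max(|u|,u^2)\psi(y),\qquad \psi\Big(\sum_{\ell\le d}y_\ell\Big)\le d\sum_{\ell\le d}\psi(y_\ell).$$
Also $\psi(y)\le2|y|$ and $|y|\le\psi(y)+\min(1,\sqrt{\psi(y)})$. For $r\ge0$,
$$\ln\frac2{1+r}+\frac{r-1}2\ \lesssim\ \psi(r-1)\ \lesssim\ r\ln r-r+1.\tag{1}$$
Since $\psi(a+y)\le\psi(a)+\psi'(a)y+4\psi(y)$, martingale differences $\delta_\ell$ satisfy
$$\mathbb E\psi\Big(\sum\delta_\ell\Big)\le4\sum\mathbb E\psi(\delta_\ell).\tag{2}$$

Part (a) below is a variant of a standard Hellinger inequality (compare [Jay09]). Part (b) shows when a product of likelihood ratios is nearly linear.

**Lemma 3.** Let $r_1,\dots,r_d\ge0$ be adapted to a filtration $(\mathcal G_\ell)$, with $\mathbb E[r_\ell\mid\mathcal G_{\ell-1}]=1$. Put
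$$\Lambda_\ell=r_1\cdots r_\ell,\qquad h_\ell=\mathbb E[\psi(r_\ell-1)\mid\mathcal G_{\ell-1}],\qquad H=\sum h_\ell,\qquad Y=\Lambda_d-1-\sum(r_\ell-1).$$

(a) $\mathbb E\psi(\Lambda_d-1)\lesssim\mathbb E\min(1,H)$.

(b) For $0<\eta\le1$ and $x\ge8$,
$$\mathbb E\psi(Y)\lesssim\Big(\eta^{1/6}+\frac1{\ln x}\Big)\sum\mathbb E[r_\ell\ln r_\ell]+xd\Pr(H>\eta).$$

*Proof.* (a) Let $\tau$ be the first $\ell\ge0$ at which $\Lambda_\ell>2$, or $h_1+\dots+h_{\ell+1}>1$, or $\ell=d$. By (2), $\mathbb E\psi(\Lambda_\tau-1)\le16\,\mathbb E\min(1,H)$. Moreover,
$$\mathbb E|\Lambda_d-\Lambda_\tau|\le2\,\mathbb E[\Lambda_\tau;\tau<d]\le4\Pr(H>1)+4\,\mathbb E\psi(\Lambda_\tau-1).$$
These two bounds prove (a).

(b) First suppose that $H\le\eta$ always. The variable $Y$ is the last value of the martingale $Y_p=\sum_{\ell\le p}(\Lambda_{\ell-1}-1)(r_\ell-1)$. Put $\rho=\eta^{1/6}$. Let $\tau$ be the first index with $|\Lambda_\tau-1|>\rho$, or $d$ if there is none. By (2),
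$$\mathbb E\psi(Y_\tau)\lesssim\rho\,\mathbb EH,\qquad\mathbb E\psi(\Lambda_\tau-1)\lesssim\mathbb EH.$$
We have $Y-Y_\tau=\Lambda_d-\Lambda_\tau-\sum_{\ell>\tau}(r_\ell-1)$. Applying (a) and (2) conditionally on $\mathcal G_\tau$ gives
$$\mathbb E|Y-Y_\tau|\lesssim\sqrt\eta\;\mathbb E[\Lambda_\tau+1;\tau<d]\lesssim\sqrt\eta\,\rho^{-2}\,\mathbb EH.$$
Hence $\mathbb E\psi(Y)\lesssim\eta^{1/6}\mathbb EH$.

In general, let $r'_\ell=r_\ell$ if $h_1+\dots+h_\ell\le\eta$, and $r'_\ell=1$ otherwise. This choice is predictable, so the corresponding $Y'$ satisfies $\mathbb E\psi(Y')\lesssim\eta^{1/6}\mathbb EH$. Conditioning just before the first altered index gives
$$\mathbb E|Y-Y'|\le2\,\mathbb E[\Lambda'_d;H>\eta]+2d\Pr(H>\eta).$$
Now use
$$\Lambda'_d\le2+\psi(Y')+xd+\sum r_\ell\mathbf 1_{r_\ell>x},\qquad r\mathbf 1_{r>x}\lesssim\frac{r\ln r-r+1}{\ln x}.$$
Finally, $\mathbb EH\lesssim\sum\mathbb E[r_\ell\ln r_\ell]$ by (1). ∎

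**Lemma 4.** Let $Z_1,\dots,Z_n$ be independent Poisson variables of mean $\lambda$, and let $M$ be a function of $Z$ and independent randomness. Let $P$ be the law of $M$, and $P_i$ its law when $Z_i$ is increased by one. Then $\lambda\sum_i\mathrm{KL}(P_i\|P)\le I(Z;M)$.

*Proof.* The density of $P_i$ with respect to $P$ is $r=\mathbb E[Z_i\mid M]/\lambda$. Every law of mean $\lambda r$ has divergence at least $\lambda(r\ln r-r+1)$ from Poisson$(\lambda)$. Averaging over $M$ gives $I(Z_i;M)\ge\lambda\,\mathrm{KL}(P_i\|P)$. Sum over $i$, using independence. ∎

### 2.2 The hard distribution

Let $C$ be the largest power of 4 not exceeding $(\log n)^{1/10}$. Set
$$D=C^5,\quad g_j=(2C^2)^j,\quad N=g_{D+1}\lceil\log^2n\rceil,\quad T=\frac N{32C},\quad k_0=\frac k{10^6}.$$
Then $N=n^{o(1)}$.

The stream has $N$ *steps*. Each step inserts a multiset of items in sorted order. A *$j$-slot* is an aligned interval of $g_j$ steps. A *burst* of item $i$ in a slot inserts one copy of $i$ in every step of the slot.

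**Decoys.** For each level $0\le j\le D$, each $j$-slot and each item, insert an independent Poisson$(\lambda_j)$ number of bursts, where
$$\lambda_0=\frac{k_0N}{nC^2},\qquad\lambda_j=\frac{\lambda_0}{Dg_j}\quad(j\ge1).$$

**Needles.** A *type* is a pair $(j,d)$ with $1\le j\le D$ and $d\in\{1,4,16,\dots,C/4\}$. For this type, group the $j$-slots into *frames* of $2C$ slots, and the frames into *blocks* of $4d$ frames. Each block lies inside one $(j+1)$-slot.

A *needle* of this type picks a uniformly random item and activates each block independently with probability 1/2. In each of the first $d$ frames of an active block, it places one burst of its item. The slot is chosen independently and uniformly from the first half of the frame. For each type, insert a Poisson$(\sqrt k)$ number of independent needles.

A needle inserts at most $4T$ copies, and at least $T$ copies except with probability $e^{-\Omega(\log^2n)}$. There are at most $\log n$ types, so
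$$\sum_i\operatorname{Var}f_i\le2k_0N^2/C^2+16T^2\sqrt k\log n\le kT^2/200.$$
Also $\mathbb Ef_i\le\operatorname{Var}f_i\le1$, which gives $\mathbb E\|f\|_2^2\le kT^2/100$. Thus, with probability at least 0.98, the stream has length at most $kT^2\le n$ and every needle item is heavy.

Fix the algorithm's coins so that, with probability at least 0.6, its output has at most $4k$ items and contains all needle items. Let $M_t$ be its state after step $t$, and put $A=S/k_0$.

### 2.3 Choosing a scale

Let $\iota$ be an independent uniform item. We study the effect of adding bursts of $\iota$. All expectations refer to the distribution without these additions.

For a multiple $u$ of $g_j$, let $\mathcal F_{j,u}$ be generated by $\iota$, all needles, all decoys of level above $j$, and all decoys that end by step $u$. Given $\mathcal F_{j,0}$, the states at the boundaries of $j$-slots form a Markov chain. For a $j$-slot $a=(u,u+g_j]$, write $\mathcal F_a=\mathcal F_{j,u}$.

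**Attention.** Given $\mathcal F_{0,t-1}$, let $\rho_t$ be the likelihood ratio of $M_t$ for adding one copy of $\iota$ in step $t$. Put $q_t=\mathbb E[\psi(\rho_t-1)\mid\mathcal F_{0,t-1}]$. Lemma 4 and (1) give $\mathbb Eq_t\lesssim S/(n\lambda_0)$. Define
$$X_a=\min\Big(1,\sum_{t\in a}q_t\Big),\qquad\Phi_j=\sum_{j\text{-slots }a}\mathbb EX_a.$$
Then $\Phi_0\lesssim C^2A$, and
$$\Phi_j-\Phi_{j+1}=\sum_{(j+1)\text{-slots }v}\mathbb E\Big(\sum_{j\text{-slots }a\subset v}X_a-1\Big)_+\ \ge0.\tag{3}$$

Given $\mathcal F_a$, let $\rho_a$ be the likelihood ratio of the state at the end of $a$ for adding a burst of $\iota$ in $a$. It is a conditional expectation of $\prod_{t\in a}\rho_t$. Jensen's inequality and Lemma 3(a) give
$$\mathbb E[\psi(\rho_a-1)\mid\mathcal F_a]\lesssim\mathbb E[X_a\mid\mathcal F_a].\tag{4}$$

**Information.** Take $j$-slots $a<b$ in the same $(j+1)$-slot. Let $K_{a,b}$ be the expected divergence, given $\mathcal F_a$, of the state at the end of $b$ with a burst of $\iota$ added in $a$ from that state without it. By data processing, $K_{a,b}$ is nonincreasing in $b$. Let $I_j$ be the sum of $K_{a,b}$ over all such pairs. We claim that
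$$\sum_{j=1}^DI_j\le DC^2A.\tag{5}$$

Fix $0\le t<N$ and put $u_j=g_j\lfloor t/g_j\rfloor$. Let $\mathcal A$ be generated by the decoys that end after step $t$. List chronologically the $j$-slots inside $(u_{j+1},u_j]$, for $j=D,\dots,1$. For such a slot $a$, let $Z_a$ be its vector of level-$j$ decoy counts. The fields $\mathcal F_a$ increase along the list, and each determines all earlier vectors. By the chain rule,
$$\sum_aI(Z_a;M_t\mid\mathcal F_a,\mathcal A)\le S.$$

Let $b$ be the $j$-slot containing step $t+1$. The state at its end is determined by $M_t$, $\mathcal A$ and the needles, and $Z_a$ is independent of $(\mathcal F_a,\mathcal A)$. By data processing and Lemma 4, the term for $a$ is at least $n\lambda_jK_{a,b}$. Averaging over $t$ proves (5), because $n\lambda_jg_j/N=k_0/(DC^2)$.

By (3) and (5), we can fix $j\in[D]$ with
$$I_j\lesssim C^2A,\qquad\Phi_j-\Phi_{j+1}\lesssim C^2A/D=A/C^3.\tag{6}$$
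Number the $j$-slots consecutively. The ranges $(2Cd,8Cd)$ are disjoint for the $\log_4C$ values of $d$, so we can also fix $d$ with
$$\sum_{2Cd<b-a<8Cd}K_{a,b}\lesssim C^2A/\log C.\tag{7}$$

### 2.4 A needle of type $(j,d)$ is hard to see

Consider one block. Let $\mathcal G_\ell$ be the field $\mathcal F_{j,u}$ at the end of its $\ell$-th frame, with $\mathcal G_0$ at its start. For $\ell\le d$, given $\mathcal G_{\ell-1}$, let $r_\ell$ be the likelihood ratio of the state at the end of frame $\ell$ for adding that frame's randomly placed burst of $\iota$. We use the notation of Lemma 3.

Let $\mathcal E$ be generated by $\mathcal G_0$ and the state at the end of the block. The likelihood ratio of that state for activating the block is $R=\mathbb E[\Lambda_d\mid\mathcal E]$. With $R_\ell=\mathbb E[r_\ell\mid\mathcal E]$,
$$\mathbb E\psi(R-1)\lesssim d\sum_\ell\mathbb E\psi(R_\ell-1)+\mathbb E\psi(Y).\tag{8}$$

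**The linear term.** The variable $R_\ell$ is the likelihood ratio for adding only the burst of frame $\ell$. By (1), convexity of divergence and monotonicity of $K_{a,b}$,
$$\mathbb E\psi(R_\ell-1)\lesssim\frac1C\sum_a\frac1{4Cd}\sum_bK_{a,b}.$$
Here $a$ ranges over the first half of frame $\ell$, and $b$ over the second half of the block. By (7), the first term of (8), summed over all blocks, is $O(A/\log C)$.

**The remainder.** In the same way, $\mathbb E[r_\ell\ln r_\ell]\le C^{-2}\sum_{a,b}K_{a,b}$, where $a$ and $b$ range over the two halves of frame $\ell$. By (6),
$$\sum_{\text{blocks}}\sum_\ell\mathbb E[r_\ell\ln r_\ell]\lesssim A.\tag{9}$$

Set $\eta=C^{-1/2}$. To bound $\Pr(H>\eta)$, let $V_\ell$ be the sum of $X_a$ over frame $\ell$, and put
$$V'_\ell=\min(1,V_\ell),\qquad v_\ell=\mathbb E[V'_\ell\mid\mathcal G_{\ell-1}],\qquad\omega=\Big(\sum V_\ell-1\Big)_+.$$
Convexity and (4) give $h_\ell\lesssim C^{-1}\mathbb E[V_\ell\mid\mathcal G_{\ell-1}]$. So $H>\eta$ implies $\sum\mathbb E[V_\ell\mid\mathcal G_{\ell-1}]\ge2W$, for a fixed $W=\Omega(\sqrt C)$ with $W\ge1$. One of three events then occurs.

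1. $\sum\mathbb E[V_\ell-V'_\ell\mid\mathcal G_{\ell-1}]\ge W$. This has probability at most $\mathbb E\omega$.
2. $\sum V'_\ell\ge2$. This also has probability at most $\mathbb E\omega$.
3. $\sum v_\ell\ge W$ and $\sum V'_\ell<2$. The partial sums of $v_\ell$ reach 1 with probability at most $\mathbb E\sum V_\ell$, and are at most 2 when they first do. From that index onward, $\exp\sum(v_\ell/2-V'_\ell)$ is a supermartingale. So this event has probability at most $e^{3-W/2}\,\mathbb E\sum V_\ell$.

Summing over blocks and using (3) and (6),
$$\sum_{\text{blocks}}\Pr(H>\eta)\lesssim\Phi_j-\Phi_{j+1}+e^{-W/2}\Phi_0\lesssim A/C^3.$$
Apply Lemma 3(b) with $x=C$, using (9) and $d\le C$. Together with the linear term, this gives
$$\sum_{\text{blocks}}\mathbb E\psi(R-1)\lesssim A/\log C.\tag{10}$$

### 2.5 Conclusion

Let $P$ be the joint law of $\mathcal F_{j,0}$ and the states at block boundaries. Let $P^+$ be their law when one extra needle of type $(j,d)$ is added on item $\iota$. Blocks are activated independently with probability 1/2. The chain rule, (1) and (10) therefore give
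$$\mathrm{KL}(P\|P^+)=\sum_{\text{blocks}}\mathbb E\ln\frac2{1+R}\lesssim\frac A{\log C}.$$

Consider the event that the output contains all original needle items but not $\iota$. Under $P$ it has probability at least $0.6-4k/n\ge1/2$. Let $p$ be its probability under $P^+$.

By the Poisson identity $\mathbb E[Z\,g(Z)]=\lambda\,\mathbb Eg(Z+1)$, the quantity $\sqrt k\,p$ is the expected number of needles of this type whose item is omitted while the items of all other needles are output. There is never more than one such needle, so $p\le1/\sqrt k$.

Hence $\mathrm{KL}(P\|P^+)\ge\frac14\ln k-\ln2$. It follows that $S=k_0A\gtrsim k\log k\log\log n$. ∎

## 3. A detector with short records

We take $w$ to be a power of two that is at least $\log_2(nm)$ and larger than an absolute constant. The notation $o(1)$ refers to $w\to\infty$.

For an interval $I$ of the stream, let $F(I)$ be the sum of its squared frequencies. Write $F$ for the whole stream. The function $F(\cdot)$ is superadditive over disjoint intervals.

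**Proposition 5.** Let $T=2^J$ with $2^{10}\le T\le m$, and let $\kappa\le w^4$ be a positive integer. There is an online algorithm that announces at most $2000\kappa$ items and has the following property. If a prefix has $F\le\kappa T^2$ and contains $20T$ occurrences of $i^*$, then $i^*$ is announced within that prefix with probability at least $1/100$.

Version I of the algorithm uses $O(w+\kappa\log^3w)$ bits. Version II uses $O(w^3+\kappa\log w)$ bits.

In the analysis, we end the stream at the $20T$-th occurrence of $i^*$.

The detector samples occurrences at rate about $1/T$ and follows each sampled item for as long as it keeps recurring. It stores only $O(\log w)$ bits per sample, and occasionally recovers the full name in a shared register. Short fingerprints, shared registers and checks of doubling length come from the sample-and-check algorithms of [BGW20] and especially [VY25]. To handle worst-case order we add three things: padding, a sampler that tolerates bursts, and a clock that speeds up when memory fills.

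### 3.1 Padding

We insert blanks into the stream and label the resulting positions $1/U,2/U,\dots$, for a parameter $U$. Each position has measure $1/U$. Lengths $|I|$ and integrals refer to this measure. The detector halts if the position exceeds $T$. Define
$$\operatorname{dens}(t)=\max_{I\ni t}\frac{F(I)}{T|I|}.$$
Call $t$ *regular* if $\operatorname{dens}(t)\le w^{20}$, and *tame* if $\operatorname{dens}(t)\le w^{30}$.

**Lemma 6.** Blanks can be inserted online so that, with probability $1-o(1)$, the stream ends by position $T$ and at most $T/32$ occurrences of $i^*$ are irregular. Version I uses $O(w)$ bits. Version II uses $O(w^3)$ bits and also ensures $\operatorname{dens}(t)\lesssim\kappa$ everywhere.

*Proof.* In this proof, $u$ and $t$ index the original updates. We compute a strictly increasing integer sequence $M(t)$, with $M(0)=0$, and put update $t$ at position $M(t)/U$.

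*Version I.* Let $d=\Theta(w^{2/3})$ be a power of two. Choose 4-wise independent signs $s_i$, a pairwise independent map $i\mapsto(\alpha_i,\beta_i)\in[d]^2$, and uniform vectors $p,q\in[w^2]^d$. These take $O(w)$ bits. Let $X(t)$ be the sum of $s_ip_{\alpha_i}q_{\beta_i}$ over the first $t$ updates $i$.

Fix an interval $(u,t]$. By Chebyshev's inequality, the $d\times d$ matrix of signed bucket sums has squared Frobenius norm at least $F(u,t]/2$, except with probability $O(d^{-2})$. For any nonzero vector $y$, we have $\Pr(|\langle p,y\rangle|<\|y\|_\infty/2)\le w^{-2}$, as one sees by conditioning on all coordinates of $p$ but one. Apply this to $q$ and then to $p$. Except with probability $O(w^{-4/3})$,
$$F(u,t]\lesssim d^2(X(t)-X(u))^2.\tag{11}$$

For each $0\le r\le2w$, keep a multiple $Y_r$ of $2^r$, initially zero. Whenever $|X-Y_r|\ge2^{r+1}$, reset $Y_r=2^r\lfloor X/2^r\rfloor$ and add $4^r$ to $M$. Also add 1 to $M$ at each update. Given $X$, each $Y_r$ takes $O(1)$ bits. A change of $2^{r+2}$ in $X$ forces a reset of $Y_r$, so
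$$M(t)-M(u)\gtrsim(X(t)-X(u))^2.\tag{12}$$

Between consecutive resets of $Y_r$, the value $X$ changes by at least $2^r$. Every interval splits into $O(w)$ dyadic intervals. So level $r$ contributes to $M$ at most $O(w)$ times the sum of the squared increments of $X$ over all dyadic intervals. That sum has expectation $O(w\cdot w^8F)$. Thus the final $M$ has expectation $O(w^{11}F)$. With $U=w^{12}\kappa T$, the stream ends by position $T$ with probability $1-o(1)$.

Fix an update $t$. For each $r\le2w$, take the shortest interval $(u,t]$ and the shortest interval $(t,v]$ whose $F$-value is at least $2^r$, if they exist. With probability $1-O(w^{-1/3})$, all of them satisfy (11). Now
$$F[u,v]\le3\big(1+F(u,t]+F(t,v]\big)\qquad(u\le t\le v).$$
So (12) bounds the density at update $t$ by $O(d^2U/T)\le w^{20}$. Markov's inequality bounds the number of irregular occurrences of $i^*$.

*Version II.* We use a smooth histogram [BO07]. A linear AMS sketch with $O(w)$ counters gives positive integer estimates $E(u,t]$. With probability $1-o(1)$, all of them lie between $F(u,t]$ and $2F(u,t]$.

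Keep a list of checkpoints, initially $\{0\}$, each with its prefix sketch and its value of $M$. At update $t$, set
$$M(t)=\max_{\text{checkpoints }u}\big(M(u)+E(u,t]\big).$$
While three consecutive checkpoints $u<u'<u''$ have $E(u,t]\le4E(u'',t]$, delete $u'$. Then add $t$ as a checkpoint. There are $O(w)$ checkpoints, so the space is $O(w^3)$.

Superadditivity gives $M(t)\le2F$, so we take $U=2\kappa T$. After a deletion, the triangle inequality gives $F(u,t']\le16F(u'',t']$ at all later times $t'$. Comparing any $u<t$ with the first checkpoint at or after $u$ therefore yields $F(u,t]\le16(M(t)-M(u))$. Hence the density is $O(U/T)=O(\kappa)$ everywhere. ∎

From now on, fix a padded stream satisfying Lemma 6. For a nonblank position $x$, let $a_x$ be its item, and let $c(x,t)$ count the occurrences of $a_x$ in $[x,t]$. Put
$$A_\rho(t)=\{x<t:\ c(x,t)\ge\rho(t-x)\}.$$

**Lemma 7.**

(a) $\#A_\rho(t)\lesssim w\operatorname{dens}(t)\,T/\rho$.

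(b) $\int\#A_\rho\le F/\rho$.

(c) In Version II, $\int(\#A_\rho)^2\lesssim\kappa TF/\rho^2$.

(d) The positions that are not tame have measure at most $2T/w^{26}$.

*Proof.* (a) The members $x$ with $2^r\le c(x,t)<2^{r+1}$ lie in an interval $I\ni t$ of length $O(2^r/\rho)$. Each belongs to an item with at least $2^r$ occurrences in $I$, so there are at most $F(I)/2^r$ of them. Sum over $r$.

(b) Let $t_x$ be the last $t$ with $x\in A_\rho(t)$, omitting those $x$ for which there is none. Put $J_x=(x,t_x]$. Then $|J_x|\le c(x,t_x)/\rho$. Hence, for every interval $I$,
$$\sum_{[x,t_x]\subseteq I}|J_x|\le F(I)/\rho.$$
Take $I$ to be the whole stream.

(c) Consider the $J_y$ that meet $J_x$ and are no longer than it. All the corresponding $[y,t_y]$ lie in one interval of length at most $3|J_x|$. By the last display, their lengths $|J_y|$ sum to $O(\kappa T|J_x|/\rho)$. Summing over $x$ bounds $\sum_{x,y}|J_x\cap J_y|$.

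(d) These positions are covered by intervals with $|I|<F(I)/(w^{30}T)$. A minimal subcover splits into two families of disjoint intervals. Apply superadditivity. ∎

### 3.2 The algorithm

Set
$$K=300,\quad R=w^2,\quad Q=w^{25}=2^B,\quad G=w^{30},\quad P=w^{90},\quad\Phi=w^{310}.$$
Choose a 129-wise independent hash $h:[n]\times[P]\to\{0,\dots,2T-1\}$. Independently, choose a pairwise independent fingerprint $\varphi:[n]\to[\Phi]$. We call a pair $(i,e)\in[n]\times[P]$ an *appointment*, scheduled for time $h(i,e)$.

A *watch* of rate $\rho$ started at $x$ stores $x$, $a_x$ and the count $c(x,t)$. It *lapses* at the first $t$ with $c(x,t)<\rho(t-x)$. The detector has a *birth register* and a *probe register*, each holding one watch. It also has a table of short records called *tokens*.

**Clock.** For $0\le b\le B$ and a large constant $C_1$, let
$$s_b=\lceil\sqrt w+C_1\kappa B\rceil\ \text{ in Version I},\qquad s_b=\lceil\sqrt w+C_1\kappa2^{-b/4}\rceil\ \text{ in Version II}.$$
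Put $S_b=\sum_{b'<b}s_{b'}$. The table has capacity $S_{B+1}$. On moving to the next position, a clock $\theta$ advances by $2^b/U$. Here $b\le B$ is the largest index such that the table has at least $S_b$ tokens. We call $2^b$ the *speed*.

**Births.** Let $x$ be nonblank, $0\le j\le J$ and $e\in[P]$. The *trial* $(x,j,e)$ *fires* if $h(a_x,e)-\lfloor x\rfloor\in[0,2^j)$ and a fresh coin of bias $2^{-j}/P$ shows heads. This has probability $1/(2TP)$.

If the birth register is free and the table is not full, one firing trial starts a watch of rate $Q$.

- For $j<J$, the watch is abandoned if its count reaches $2^{j+1}$. If it lapses with count in $[2^j,2^{j+1})$, it creates a token of level $j$.
- For $j=J$, the watch announces its item and stops if its count reaches $T$.

Counts are checked before lapses. A lapse frees the register.

**Tokens.** A token born from $(x,j,e)$ stores $e$, $\varphi(a_x)$, its current level $j$, a pulse counter, and its *age* $\lfloor\theta(t)/2^j\rfloor-\lfloor\theta(x)/2^j\rfloor$. It is discarded whenever its age is at least $K$, including at creation. The age can be updated, and converted to level $j+1$, from the current value of $\theta$ without storing $x$.

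A token is never discarded while $\theta(t)-\theta(x)\le(K-1)2^j$. Every live token satisfies
$$t-x\le\theta(t)-\theta(x)<K2^j.\tag{13}$$
The token *matches* item $i$ at position $t$ if $\varphi(i)$ equals its fingerprint and $|h(i,e)-t|\le2K2^j$. By (13), it always matches the item it was born from.

**Probes.** For $j<J$, put
$$p_j=\min(1,R/2^j),\qquad r_j=p_j2^j,\qquad g_j=\lceil2^j/G\rceil.$$
Each nonblank position is *$j$-marked* with probability $p_j$, independently over positions and levels. If $y$ is $j$-marked and some level-$j$ tokens match $a_y$, they request a level-$j$ *probe*. These tokens are its *clients*.

If $g_j=1$, the probe succeeds at once. Otherwise it needs the probe register, and is ignored if that register is taken. It runs a watch of rate $1/w$ and succeeds when the count reaches $g_j$. It is abandoned if it lapses or has no clients left.

A successful probe gives each client one pulse. After $r_j$ pulses, a token moves to level $j+1$ and resets its counter. On reaching level $J$, it announces the probed item and is removed.

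**Order of operations.** At each position, do the following.

1. Advance $\theta$ and discard expired tokens.
2. Update the watches and carry out the probes with $g_j=1$.
3. Start new register probes and new trials.

The last part does not change the set of tokens or their levels. The detector stops after $2000\kappa$ announcements. We ignore this cap until §3.5.

A token takes $O(\log w)$ bits, including a client flag. Everything else, apart from padding, takes $O(w)$ bits. The capacity is $O(\sqrt w\log w+\kappa\log^2w)$ in Version I and $O(\sqrt w\log w+\kappa)$ in Version II. This gives the claimed space bounds.

### 3.3 Bounding the load

Imagine a rate-$Q$ watch started at $x$ and run until it lapses or the stream ends. Let $\beta$ be its final count, and put $\operatorname{lev}(x)=\min(J,\lfloor\log_2\beta\rfloor)$. This depends only on the padded stream.

Call $(x,e)$ a *seed*, with appointment $(a_x,e)$, if the trial $(x,\operatorname{lev}(x),e)$ fires. Only seeds produce tokens or announcements, and each produces at most one of either.

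Call a token *honest* if all its pulses came from its birth item. To control dishonest tokens we use three definitions.

- An appointment $(i,e)$ is *$j$-visible* if $i$ has at least $2^{j-1}/G$ occurrences within distance $4K2^j$ of $h(i,e)$.
- Distinct appointments $(i,e)$ and $(i',e)$ *clash at level $j$* if both are $j$-visible, $\varphi(i)=\varphi(i')$, and $|h(i,e)-h(i',e)|\le6K2^j$.
- A *witness at $t$* consists of levels $j'\le j\le J$ and a pair that clashes at level $j'$, such that one member $(i,e)$ is $j$-visible and satisfies $|h(i,e)-t|\le4K2^j$.

**Lemma 8.**

(a) Given any value of $h(\alpha)$, the expected number of seeds with appointment $\alpha$ is $O(w^{-64})$.

(b) If a dishonest token is present or announces at $t$, there is a witness at $t$. If it announces, there is a witness at every position.

(c) For tame $t$, a witness at $t$ exists with probability $O(w^{-38})$.

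*Proof.* (a) We claim that an item has at most $2Q2^j$ occurrences of level $j$ in a time interval of length $2^j$. For $j=J$, this follows from $f_i\le\sqrt\kappa\,T$. For $j<J$, cover these occurrences greedily by disjoint rate-$Q$ watches. Every watch but the last lapses inside the interval, having counted fewer than $Q$ occurrences per unit time. The last counts fewer than $2^{j+1}$. This proves the claim. The expected number of seeds is therefore at most $\sum_j2Q/P$.

(b) Say that $i$ *supports* a token at level $j$ if it creates the token at that level or gives it a pulse there. Let $(x,e)$ be the token's seed. By (13), $i$ then has at least $2^j/G$ occurrences in $[x,x+K2^j]$, and $|h(i,e)-x|\le3K2^j$. So $(i,e)$ is both $j$-visible and $(j+1)$-visible.

The levels of consecutive supports differ by at most one. Hence the last change of supporting item gives a clash. If the token now has level $j$, its latest support had level $j$ or $j-1$, so this clash gives a witness at $t$. For $j=J$, the distance condition holds at every position.

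(c) Fix $j'\le j$ and $e$. Let $I$ consist of the positions within $14K2^j$ of $t$. It contains all the relevant occurrences. There are $O(G^2F(I)/4^j)$ possible items $i$.

Consider the windows of radius $4K2^{j'}$ around the possible values of $h(i',e)$. They split into $O(2^{j'})$ families of disjoint subintervals of $I$. So the number of pairs consisting of an item $i'$ and a hash value that makes it $j'$-visible is $O(G^2F(I)/2^{j'})$.

For each choice of $i$ and such a pair, the conditions on $h(i',e)$, $h(i,e)$ and $\varphi$ hold with probability $O(T^{-1}\cdot2^{j'}T^{-1}\cdot\Phi^{-1})$. The total is $O(G^4\operatorname{dens}(t)^2/\Phi)$. Sum over the $O(w^2P)$ choices of $j$, $j'$ and $e$. ∎

Write $A^{(b)}(t)=A_{2^b/(8K)}(t)$. Let $\lambda_b(t)=\#A^{(b)}(t)/(2T)$, which is the expected number of seeds at these positions.

We define a deterministic speed bound $\sigma$. If $t$ is not tame, let $\sigma(t)=Q$. Otherwise let
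$$\sigma(t)=\max\big(\{1\}\cup\{2^{b+1}:\ b<B,\ \lambda_b(t)>s_b/4\}\big).$$
In Version I, Lemma 7(b) gives $2^b\,|\{\lambda_b>s_b/4\}|\lesssim T/(C_1B)$. In Version II, Lemma 7(c) bounds the same quantity by $O(2^{-b/2}T/C_1^2)$. With Lemma 7(d) and large $C_1$, we get
$$\int\sigma\le2T.\tag{14}$$

Fix a regular occurrence $x$ of $i^*$ and an index $e^*$. Put $\alpha^*=(i^*,e^*)$, and let $\Pr^*$ denote probability conditioned on $(x,e^*)$ being a seed. Under $\Pr^*$, the value $h(\alpha^*)$ is uniform on $2^{\operatorname{lev}(x)}$ consecutive integers starting at $\lfloor x\rfloor$. Given this value, the other values of $h$ are uniform and 128-wise independent.

A *global failure* is any of these events:

- **(G1)** For some $j$, an item has $r_j$ $j$-marks among at most $2^j/4$ consecutive occurrences.
- **(G2)** The appointment $\alpha^*$ has a second seed.
- **(G3)** The appointment $\alpha^*$ clashes with another one.

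A *local failure at $t$* is any of these events:

- **(L1)** There is a witness at $t$ not involving $\alpha^*$.
- **(L2)** An appointment other than $\alpha^*$ has two seeds, one of them in $A^{(0)}(t)$.
- **(L3)** For some $b$ with $\lambda_b(t)\le s_b/4$, at least $s_b/2$ appointments other than $\alpha^*$ have a seed in $A^{(b)}(t)$.

**Lemma 9.** Under $\Pr^*$, a global failure has probability $o(1)$, and a local failure at a tame position has probability at most $w^{-30}$. If there is neither a global failure nor a local failure at $t$, then after position $t$:

1. every token is honest and has its seed in $A^{(0)}(t)$;
2. there are fewer than $S_{b+1}$ tokens, for every $b\le B$ with $\lambda_b(t)\le s_b/4$.

In particular, the next speed is at most $\sigma(t)$.

*Proof.* A Chernoff bound and a union bound show that (G1) has probability at most $mw\,e^{-\Omega(R)}$. Lemma 8(a) handles (G2).

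For (G3) at level $j$, let $I$ be the window of radius $10K2^j$ around $h(\alpha^*)$. We claim that $\mathbb E^*F(I)\lesssim w^{20}T2^j$. For $j\ge\operatorname{lev}(x)$, this holds because $x\in I$. For smaller $j$, the $2^{\operatorname{lev}(x)}$ possible windows split into $O(2^j)$ disjoint families inside an interval of length $O(2^{\operatorname{lev}(x)})$ around $x$, and averaging gives the claim. There are $O(G^2F(I)/4^j)$ possible partners, and each clashes with probability $O(2^j/(T\Phi))$. Summing over $j$ gives $o(1)$.

The calculation in Lemma 8(c) applies unchanged to (L1). Event (L2) has probability $O(\lambda_0(t)w^{-64})=O(w^{-33})$, by Lemmas 7(a) and 8(a).

For (L3), we use the following bound [BR94]. If $X$ is a sum of $q$-wise independent indicators with mean $\mu$, where $q\ge4$ is even, then
$$\Pr(|X-\mu|\ge a)\le8\big((q\mu+q^2)/a^2\big)^{q/2}.$$
With $q=128$ and $s_b\ge\sqrt w$, this gives $O(w^{-32})$ for each $b$.

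Now assume there is no failure. Tokens are honest by Lemma 8(b). An honest level-$j$ token with seed at $x'$ has $c(x',t)\ge2^j/8$, either from its birth or because (G1) does not occur. If the speed has been at least $2^b$ since $x'$, then (13) gives $x'\in A^{(b)}(t)$. The case $b=0$ proves the first assertion.

Suppose there are at least $S_{b+1}$ tokens. We claim that at least $s_b-1$ of them have seeds in $A^{(b)}(t)$. For $b=0$ this was just shown. For $b\ge1$, go back to the last position at which the number of tokens rose to $S_b$ from below. The speed has been at least $2^b$ since then, and at least $s_b$ of the present tokens were created later. As there is only one birth register, at most one of these has an earlier seed. This proves the claim.

These seeds have distinct appointments, because (G2) and (L2) do not occur. At least $s_b-2\ge s_b/2$ of those appointments differ from $\alpha^*$. Since (L3) does not occur, $\lambda_b(t)>s_b/4$. ∎

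### 3.4 Following the heavy item

We use the one-sided maximal inequality. For a nonnegative sequence $(z_r)$, at most $\sum z_r/\lambda$ indices begin a segment whose average exceeds $\lambda$. To see this, cover these indices greedily by disjoint such segments.

Let $x$ be one of the first $T$ occurrences of $i^*$, and list the occurrences from $x$ onward as $y_0=x,y_1,\dots$. Call $x$ *good* if, for all $1\le\ell\le16T$,
$$\int_{[y_0,y_\ell)}\sigma\le8\ell\qquad\text{and}\qquad\#\{r<\ell:\ y_r\text{ is irregular}\}\le\ell/8.\tag{15}$$
By (14), Lemma 6 and the maximal inequality, each condition excludes at most $T/4$ occurrences. So at least $T/2$ occurrences are good. Every good occurrence is regular.

**Lemma 10.** If $x$ is good, then with $\Pr^*$-probability at least $1/2$ the seed $(x,e^*)$ leads to an announcement of $i^*$.

*Proof.* We discard global failures, at a cost of $o(1)$.

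*The trial is admitted.* A competing trial must start in $\{x\}\cup A_Q(x)$. The probability that such a trial fires with an appointment other than $\alpha^*$ is at most
$$(J+1)\big(1+\#A_Q(x)\big)/(2T)\le0.01+o(1).$$
A competing level-$j$ trial with appointment $\alpha^*$ must start at one of the last $2^{j+1}$ occurrences of $i^*$. These contribute $O(w/P)$.

Also $\lambda_B(x)\lesssim w^{21}/Q=o(1)$, so by Lemma 9 the table is full with probability $o(1)$. Once admitted, the trial announces $i^*$ if $\operatorname{lev}(x)=J$. Otherwise it creates a token before $y_{2^{\operatorname{lev}(x)+1}}$. This token stays honest, since a first foreign pulse would give (G3).

*The token has enough time.* Fix $j<J$. By (15), the interval $[x,y_{32\cdot2^j})$ has length at most $256\cdot2^j$. By Lemma 9 and Markov's inequality, its tame positions with a local failure have measure at most $2^j/Q$, except with probability $O(w^{-5})$. So with probability $1-o(1)$, for every $j<J$,
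$$\theta(y_{32\cdot2^j})-\theta(x)\le257\cdot2^j.$$
The token therefore cannot expire at level $j$ before $y_{32\cdot2^j}$.

*The token gets enough pulses.* Consider the $14\cdot2^j$ occurrences $y_\ell$ with $16\cdot2^j\le\ell<30\cdot2^j$. Call one *usable* if it is regular and a rate-$1/w$ watch started there reaches count $g_j$ without lapsing.

Fewer than $4\cdot2^j$ of them are irregular. A lapse means that some segment of at most $g_j$ gaps between occurrences, beginning at $y_\ell$, has average length above $w$. By (15) and the maximal inequality, this excludes at most $248\cdot2^j/w\le2^j$ more. So at least $8\cdot2^j$ are usable. At least $4r_j$ usable occurrences are $j$-marked, except with probability $e^{-\Omega(R)}$.

If $g_j=1$, every requested probe succeeds. Otherwise fix a usable $y$ and condition on its $j$-mark. Local failures are independent of the marks. If there is none at $y$, the probe can be blocked only by a pair $(z,j')\ne(y,j)$ in which $z\le y$ is $j'$-marked and $c(z,y)<g_{j'}$. We bound the probability of a necessary condition for this, in three cases.

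1. Suppose $a_z=i^*$. Then one of the last $g_{j'}$ occurrences of $i^*$ is $j'$-marked, for some $j'$ with $g_{j'}\ge2$. This has probability at most $wR/G$.

In the other cases $a_z\ne i^*$ and $z\in A_{1/w}(y)$. The blocking probe has an honest client, whose seed $(x',e')$ is either $(x,e^*)$ or a seed in $A^{(0)}(y)$ with an appointment other than $\alpha^*$. The expected number of such seeds is $O(w^{21})$. Fix one of them.

2. Suppose $a_z=a_{x'}$. As in the first case, the probability is at most $wR/G$.
3. Suppose $a_z\ne a_{x'}$. For fixed $(z,j')$, the mark, the condition on $h(a_z,e')$ and the fingerprint agreement have joint probability $O(R/(T\Phi))$. By Lemma 7(a), there are $O(w^{23}T)$ such pairs.

The total is $O(w^{22}R/G+w^{44}R/\Phi)=O(w^{-6})$. By Markov's inequality, except with probability $O(w^{-6})$, fewer than $r_j$ marked usable occurrences have a local failure or meet one of these conditions. Take a union bound over $j$.

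Now use induction on $j\ge\operatorname{lev}(x)$. The token has reached level $j$ before $y_{16\cdot2^j}$. While it stays at that level, every unblocked marked usable occurrence gives it a pulse. So it reaches level $j+1$ by $y_{31\cdot2^j}$, before it can expire. It eventually reaches level $J$ and announces $i^*$. ∎

### 3.5 Proof of Proposition 5

Let $Z$ count the seeds at good occurrences. Let $Z'\le Z$ count those that lead to an announcement of $i^*$. Then $1/4\le\mathbb EZ\le1/2$, and Lemma 10 gives $\mathbb EZ'\ge1/8$.

Pairwise independence across appointments and Lemma 8(a) give $\mathbb EZ^2\le\mathbb EZ\,(3/2+o(1))\le1$. Hence
$$\Pr(Z'>0)\ge(\mathbb EZ')^2/\mathbb EZ^2\ge1/64.$$

It remains to account for the cap. With probability $1-o(1)$, event (G1) does not occur and, by Lemma 8, no dishonest token announces. Each announcement then comes from a distinct seed of an item with frequency at least $T/8$. Such items have at most $8F/T$ occurrences, and so at most $4\kappa$ seeds in expectation.

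The cap is therefore exceeded with probability at most $1/500+o(1)$. Including the failure of padding, the success probability is at least $1/64-1/500-o(1)\ge1/100$. ∎

## 4. Proof of Theorem 2

We may assume $k\le n$, since otherwise we can store $f$. Write $\mathcal S(k)=kw+k\log k\log w$.

Call an algorithm *counter-based* if it maintains a nonnegative integer vector $\hat f$, initially zero, and an update can raise only its own item's entry, by at most one. Entries may decrease arbitrarily. Then $f-\hat f$ is nonnegative and nondecreasing in time.

### 4.1 A known scale

**Lemma 11.** Given $\Delta>0$, there is a counter-based algorithm with $O(k)$ counters and $O(\mathcal S(k))$ bits that has the following property. If $F\le k\Delta^2$, then $\|f-\hat f\|_\infty\le\Delta$ with probability at least $1-1/k$.

*Proof.* If $\Delta>m$, output zero. If $\Delta<20\cdot2^{10}$, the promise leaves only $O(k)$ distinct items, and we count them exactly.

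Otherwise let $T$ be the largest power of two with $20T\le\Delta$. Make $L=O(\log k)$ independent repetitions. Each hashes the items universally into $\lceil k/w^3\rceil$ buckets and runs one detector per bucket, with $\kappa=400+3200\min(k,w^3)$.

If $k\le w^3$, use Version I. The total space is $O(L(w+k\log^3w))=O(kw)$. If $k>w^3$, use Version II, for a total of $O(Lk\log w)$.

Fix an item with $f_i\ge\Delta$. There are at most $k$ such items. With probability at least 1/2, its bucket has second moment at most $\kappa T^2$ up to its $20T$-th occurrence. So each repetition announces it by then with probability at least $1/200$. By a Chernoff bound, it is announced at least $L/400$ times by then, except with probability $k^{-2}$.

There are $O(Lk)$ announcements in total. Feed them to the Misra–Gries algorithm [MG82], which with $s$ entries undercounts each item in a sequence of length $N$ by at most $N/(s+1)$. With $O(k)$ entries, the error is always below $L/400$. So the item stays in this table from its $20T$-th occurrence onward.

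Attach to each table entry an exact count of its item's stream occurrences since it last entered the table. These counts form $\hat f$. ∎

### 4.2 An unknown scale

**Lemma 12.** There is a counter-based algorithm with $O(k)$ counters and $O(\mathcal S(k))$ bits such that, on any fixed prefix, $\|f-\hat f\|_\infty\le\|f\|_2/\sqrt k$ with probability at least $1-1/200$.

*Proof.* Let $f^t$ be the frequency vector after $t$ updates, and let $\nu$ be the norm at the end of the prefix. We use [BCI+17, Theorem 1]: for 4-wise independent signs $z$,
$$\mathbb E\max_{u\le t}|\langle z,f^u\rangle|<23\|f^t\|_2.$$
The Paley–Zygmund inequality gives $|\langle z,f^t\rangle|\ge\|f^t\|_2/2$ with probability at least $3/16$.

Take the running maximum of $|\langle z,f^u\rangle|$ over ten independent sign vectors. Let $N(t)$ be the median of $O(\log k)$ independent copies of this maximum. Then $N$ is nondecreasing. With probability at least 0.999,
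$$\|f^t\|_2/2\le N(t)\le2300\|f^t\|_2$$
at each first time the norm reaches $\nu2^{-r}$, for $0\le r\le\lceil\log_2(2\sqrt k)\rceil$. Consequently, $N\le2300\nu$ throughout, and $N(t)\ge\|f^t\|_2/4$ whenever $\|f^t\|_2\ge\nu/(2\sqrt k)$.

Phase $a$ consists of the updates with $2^a\le N(t)<2^{a+1}$. In it, run a fresh copy of Lemma 11 with
$$\Delta_a=c\,2^a/\sqrt k,\qquad k'=64k/c^2,\qquad c=1/20000.$$
At the end of the phase, add its estimates to a stored vector and keep only the $k'$ largest entries. The output is the stored vector plus the current phase's estimates.

Phases that end with norm below $\nu/(2\sqrt k)$ cause total error at most $\nu/(2\sqrt k)$. There are $O(\log k)$ other phases, and each ends with norm at most $8\cdot2^a$. So each satisfies the promise of Lemma 11, and its truncation loses at most $\Delta_a$ per item.

Each of these phases fails with probability at most $1/k'$, so all of them succeed with probability at least 0.999. Their total error is then at most $2\sum_a\Delta_a\le9200c\,\nu/\sqrt k\le\nu/(2\sqrt k)$. ∎

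### 4.3 The tail guarantee

We remove the largest items by a cascade of filters, in the manner of iterative sparse recovery [GLPS12].

**One filter.** Run Lemma 12 with $k=16$, and keep one extra item, the *champion*, which is counted exactly while it is held. Whenever an item's estimate exceeds the champion's count, that item becomes the champion with that count. Use this count as the champion's estimate. The filter is counter-based and uses $O(w)$ bits.

Fix an item $i$, and let $\nu$ be the norm of all other frequencies. We claim that the final error on $i$ is at most $2\nu$, except with probability $\eta=1/200$.

This is trivial if $f_i\le2\nu$. Otherwise apply Lemma 12 at the $q$-th occurrence of $i$, where $q=\lfloor2\nu\rfloor+1$. The norm is then at most $3q/2$, so the estimate of $i$ is at least $5q/8>\nu$. Thus $i$ is the champion from then on, and its error is at most $q-1$.

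**The cascade.** There are stages $s=1,\dots,\lfloor\log_4k\rfloor+1$. Put $k_s=k/4^{s-1}$. Stage $s$ hashes its input universally into $B_s=\lceil2^sk_s/\eta\rceil$ buckets and runs one filter per bucket.

The difference between a stage's input and its estimates is nondecreasing. We pass it to the next stage as an insertion stream, of length at most $m$. The stages use independent randomness and $O(kw)$ bits in total.

Let $H_0$ be the set of the $k$ largest items, and let $E_0=\|f_{-k}\|_2^2$. Suppose $|H_{s-1}|\le k_s$, and the input to stage $s$ has squared norm $E_{s-1}$ outside $H_{s-1}$. With probability at least $1-3\eta$, an item of $H_{s-1}$ has all three of these properties:

- no other item of $H_{s-1}$ shares its bucket;
- the items outside $H_{s-1}$ in its bucket have squared norm at most $E_{s-1}/(\eta B_s)$;
- its filter succeeds on it.

Let $H_s$ consist of the items of $H_{s-1}$ that lack one of them. Then $E_s\le(1+4\cdot2^{-s})E_{s-1}$.

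Iterating the expectation bound and applying Markov's inequality, the condition $|H_s|\le k_{s+1}$ first fails at stage $s$ with probability at most $(12\eta)^s$. These probabilities sum to less than 0.07. If the condition never fails, the last set $H_s$ is empty and the final residual vector has norm at most $e^2\|f_{-k}\|_2$.

Run Lemma 12 with parameter $\lceil e^4k\rceil$ on this residual stream, and add its estimates to those of all the filters. With probability at least 0.9, the error in every coordinate lies in $[0,\|f_{-k}\|_2/\sqrt k]$. This proves Theorem 2, and with Section 2 it proves Theorem 1. ∎
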